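\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Deligne Chern Classes of Flat Bundles with Singularities at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper has two parts. In the first part we show that if an algebraic vector bundle on a smooth complex variety has an integrable connection, then its Chern classes $c_p$, $p\ge2$, are torsion in Deligne--Beilinson cohomology. The variety may be open and the connection may be irregular at infinity. In the second part we take an integrable logarithmic connection on a projective manifold, with poles along a simple normal crossing divisor and with arbitrary residues. We compute the Chern character of the bundle in rational Deligne cohomology, for $p\ge2$, from the eigenbundles of the residues.
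\end{abstract}
\maketitle

\section{Introduction}

Bloch conjectured that the Chern classes $c_p$, $p\ge2$, of a flat bundle on a complex projective manifold are torsion in Deligne cohomology \cite{Bloch}. Reznikov proved the conjecture \cite{Reznikov}. The argument has two ingredients. The Deligne class is the image of the Cheeger--Simons class of the connection, which depends only on the monodromy. The Cheeger--Simons class is then shown to be torsion by combining harmonic metrics with Borel's theorem on the $K$-theory of number fields.

Our first goal is to prove Bloch's conjecture on an arbitrary smooth variety $U$, with no condition on the connection at infinity. The difficulty lies in the first ingredient. When the connection is irregular, the monodromy does not determine the algebraic bundle. For example, on an affine curve of positive genus every line bundle has a connection with trivial monodromy, while $H^2_{\cD}(U;\Z(1))=\Pic(U)$ is uncountable. We show that this phenomenon is confined to $p=1$.

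Our second goal is to compute the classes on a compactification $X$ of $U$, when the connection has logarithmic poles along a simple normal crossing divisor $D$. If the residues are nilpotent, the classes $c_p$, $p\ge2$, are torsion. For arbitrary complex residues they need not be torsion, and we express them through the eigenbundles of the residues on the strata of $D$. The formula needs some notation, so it is stated in Section \ref{log} (Theorem \ref{thm2}).

The first result is as follows.

\begin{theorem}\label{thm1}
Let $U$ be a smooth complex algebraic variety. Let $E$ be an algebraic vector bundle on $U$ which has an algebraic integrable connection. Then $c_p(E)\in H^{2p}_{\cD}(U;\Z(p))$ is torsion for all $p\ge2$.
\end{theorem}

As an application, there is a holomorphically trivial algebraic vector bundle on a smooth affine threefold which has no algebraic integrable connection (Proposition \ref{example}).

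In its use of descent, the method resembles Lott's construction of Deligne classes for families of Dirac-type operators \cite{Lott}. In that setting the spectral subspaces need not form bundles. One makes choices locally, and descent equations for Chern--Simons forms combine the choices into a global class. Here the spectral subspaces correspond to the formal eigenspaces of the connection along $D$. These do not form bundles either, because they split further where components of $D$ cross. We choose approximate projections $e_j$ onto them locally and patch. This gives a logarithmic connection
\[
\nabla'=\nabla-\sum_j\eta_je_j,
\]
where the $\eta_j$ are global closed meromorphic $1$-forms. The Chern--Simons form of the pair $(\nabla',\nabla)$ still has poles of high order. Descent equations show that for $p\ge2$ it is logarithmic modulo exact forms. In the second part the local choices are filtrations of the local system, and the descent takes place in algebraic $K$-theory.

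We now describe earlier work. For connections with regular singularities, the comparison of Cheeger--Simons and Deligne--Beilinson classes on $U$ is due to Brylinski \cite{Brylinski} and Dupont--Hain--Zucker \cite{DHZ}. Combined with Reznikov's method, it gives the regular singular case of Theorem \ref{thm1}. We know of no earlier treatment of irregular connections.

On $X$, Esnault and Viehweg computed the classes of a logarithmic connection in Hodge cohomology \cite[Appendix B]{EV1}. Esnault constructed secondary classes for nilpotent residues \cite{Esnault} and asked whether Reznikov's theorem extends to that case. Iyer and Simpson proved that it does when $D$ is smooth, using a class in $K$-theory and a patching construction suggested by Deligne \cite{IS2}. Their paper leaves normal crossings open. That case, for nilpotent residues, is Proposition \ref{nilp} below. It is the natural continuation of their work and may be available independently. Theorem \ref{thm2} goes past both the unipotent and the quasi-unipotent cases, since it puts no condition on the residues.

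Both parts rely on Mochizuki's existence theorems for harmonic metrics, which we state where they are used. We make no claims about torsion in Chow groups.

\section{Conventions}

Unless otherwise stated, $X$ is a connected projective manifold of dimension $n$, $D=\bigcup D_i$ is a simple normal crossing divisor and $U=X-D$. Sheaves are taken in the analytic topology. We put $\Q(p)=(2\pi i)^p\Q$ and
\[
\cA^*(\log D)=\Omega^*_X(\log D)\otimes_{\cO}\cA^{0,*}_X,
\]
where $\cA^{0,*}_X$ denotes smooth forms. We write $F^p$ for the part of holomorphic degree at least $p$, and $A^*(\log D)$ for the global sections.

We use differential characters on $U$ with values in $\C/\Q(p)$ \cite{CS}. A form $\gamma$ of degree $2p-1$ defines a character $a(\gamma)$, which is zero if $\gamma$ is exact. The characters with zero curvature form $H^{2p-1}(U;\C/\Q(p))$. The definition of Deligne--Beilinson cohomology by a cone \cite{EV2} gives
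\begin{equation}\label{DB}
H^{2p}_{\cD}(U;\Q(p))=
\frac{\{\text{characters with curvature in }F^pA^{2p}(\log D)\}}
{a\bigl(F^pA^{2p-1}(\log D)\bigr)}.
\end{equation}

A connection $\nabla$ has a character $\widehat\ch_p(\nabla)$ with curvature $\Tr(-\nabla^2)^p/p!$. For $\nabla_t=(1-t)\nabla_0+t\nabla_1$, we have $\widehat\ch_p(\nabla_1)-\widehat\ch_p(\nabla_0)=a(\CS_p(\nabla_1,\nabla_0))$, where
\begin{equation}\label{CS}
\CS_p(\nabla_1,\nabla_0)=\frac{(-1)^p}{(p-1)!}\int_0^1
\Tr\bigl((\nabla_1-\nabla_0)(\nabla_t^2)^{p-1}\bigr)\,dt.
\end{equation}

Let $E$ be a holomorphic vector bundle on $X$ and let $\nabla_0$ be a smooth connection with $(0,1)$-part $\overline\partial$. Then $\widehat\ch_p(\nabla_0)$ represents the Deligne--Beilinson class $\ch^{\cD}_p(E|_U)$ in (\ref{DB}) \cite{Brylinski,DHZ}. We call $\nabla_1$ a \emph{smooth logarithmic connection} if $\nabla_1-\nabla_0\in A^{1,0}(\log D;\End E)$. In this case (\ref{CS}) lies in $F^pA^{2p-1}(\log D)$. Hence $\widehat\ch_p(\nabla_1)$ also represents $\ch_p^{\cD}(E|_U)$.

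By a \emph{cover} we mean a proper, surjective, generically finite map of connected smooth varieties. Pullback by a cover $f$ is injective on rational Deligne--Beilinson cohomology, as $f_*f^*=\deg f$.

Suppose that $c_1(E)$ is torsion in $H^2(U;\Z)$. Then the rational Deligne class of $c_1(E)$ is restricted from $\Pic^0(X)\otimes\Q$, so its square is zero \cite[Section 7]{EV2}. By Newton's identities, if $\ch_p^{\cD}(E)=0$ for all $p\ge2$, then $c_p(E)$ is torsion for all $p\ge2$. We will therefore work with $\ch_p^{\cD}$.

\section{Connections on Open Varieties}

\subsection{Regulators and their rigidity}

Let $A$ be a field or a smooth $\C$-algebra, and let $K(A)$ be its $K$-theory space. This is an infinite loop space. Hence for $m>0$ there is a canonical additive class
\[
u_m\in H^m(K(A);K_m(A)_\Q)
\]
which induces the identity on $\pi_m\otimes\Q$. Every additive class of degree $m$ with coefficients in a $\Q$-vector space is obtained from $u_m$ by a linear map.

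A local system $V$ of finitely generated projective $A$-modules on $U$ has a classifying map $U\to K(A)$. Let $\kappa_m(V)\in H^m(U;K_m(A)_\Q)$ be the pullback of $u_m$. It has the following properties.
\begin{enumerate}
\item[(K1)] It is additive in short exact sequences.
\item[(K2)] It is natural for ring homomorphisms $A\to A'$.
\item[(K3)] For $A=\C$, we have $\kappa_m(V^\dagger)=\kappa_m(V)^\dagger$. Here $\dagger$ denotes the conjugate dual, and also the induced involution of $K_m(\C)$.
\end{enumerate}

Fix $p\ge2$ and write $\kappa=\kappa_{2p-1}$. Let $\rho$ be a homomorphism from $K_{2p-1}(\C)$ to a $\Q$-vector space. We call $\rho$ \emph{rigid} if, for every smooth $\C$-algebra $A$ with connected spectrum and every $x\in K_{2p-1}(A)$, the value $\rho(s_*x)$ does not depend on the point $s:A\to\C$.

The Cheeger--Simons class defines a homomorphism $\rho^{CS}:K_{2p-1}(\C)\to\C/\Q(p)$, with $\rho^{CS}\kappa(V)=\widehat\ch_p(V)$. It is rigid, because $\widehat\ch_p$ is constant along smooth paths of flat connections when $p\ge2$ \cite{CS}. Its projection to $\C/(2\pi i)^p\R$ is a nonzero multiple of the Borel regulator $\beta$. Thus $\beta$ is rigid.

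The class $\beta\kappa(V)$ is represented by a multiple of $\Tr(\omega^{2p-1})$, where $\omega$ is the self-adjoint part of the flat connection for a Hermitian metric. Correspondingly $\beta(x^\dagger)=-\beta(x)$. Borel's theorem says that if $k$ is a number field, $x\in K_{2p-1}(k)_\Q$ and $\beta(\sigma x)=0$ for all embeddings $\sigma:k\to\C$, then $x=0$ \cite{Borel}.

The next result is a form of Reznikov's theorem. We include a proof because we will use the argument again in Section \ref{log}.

\begin{proposition}\label{reg}
If $\rho$ is rigid, then $\rho\kappa(V)=0$ for every complex local system $V$ on $U$. In particular, $\widehat\ch_p(V)=0$ for $p\ge2$.
\end{proposition}
\begin{proof}
Let $\mathcal R$ be the affine $\Q$-scheme of representations $\pi_1(U)\to GL_r$. Write $V_s$ for the local system of $s\in\mathcal R(\C)$. Take a resolution of an irreducible component of $\mathcal R_\C$. Over each affine open set $\operatorname{Spec}A$ of the resolution there is a tautological local system of $A$-modules. By (K2) and rigidity, $s\mapsto\rho\kappa(V_s)$ is constant on the irreducible component. It is therefore constant on each connected component of $\mathcal R(\C)$. This applies in particular to $\rho=\beta$.

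We next show that $\beta\kappa(V)=0$. By (K1), we may assume that $V$ is irreducible. Then $V$ has a tame, purely imaginary pluriharmonic metric $h$ \cite{JZ}, \cite[Part 5]{M2}. That is,
\[
\nabla=\nabla_h+\theta+\theta^*,
\]
where $\nabla_h$ is unitary, $\theta$ has type $(1,0)$ and $(\nabla_h^{0,1}+\theta)^2=0$. The eigenvalues of $\theta$ have at most logarithmic poles along $D$, with purely imaginary residues. The connections
\begin{equation}\label{circle}
\nabla_\phi=\nabla_h+e^{i\phi}\theta+e^{-i\phi}\theta^*,\qquad 0\le\phi\le\pi,
\end{equation}
are flat \cite{S2}. They join $V$ to $V^\dagger$. By (K3), $\beta\kappa(V)=\beta\kappa(V^\dagger)=-\beta\kappa(V)$.

Finally, each irreducible component of $\mathcal R_\C$ contains a point $t$ defined over a number field $k$. Every conjugate $\sigma t$ lies in $\mathcal R(\C)$, so $\beta(\sigma\kappa(V_t))=0$ for all $\sigma$. By Borel's theorem, $\kappa(V_t)=0$. Hence $\rho\kappa$ vanishes on the whole component.
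\end{proof}

\subsection{Eigenforms at infinity}

Let $E$ be a vector bundle of rank $r$ on $X$. Let $\nabla$ be an integrable connection on $E|_U$ which is meromorphic along $D$. Let $\eta_1,\dots,\eta_r$ be closed holomorphic $1$-forms on $U$, meromorphic along $D$. For $x\in D$, write $j\sim_xk$ if $\eta_j-\eta_k$ is logarithmic at $x$.

We call the $\eta_j$ \emph{eigenforms} of $(E,\nabla)$ if, for each $x\in D$, the formal completion of $E$ has a $\nabla$-invariant decomposition
\begin{equation}\label{blocks}
\widehat E_x=\bigoplus_b\widehat E_{x,b},\qquad \rk\widehat E_{x,b}=|b|,
\end{equation}
indexed by the classes $b$ of $\sim_x$, such that $\nabla-\eta_j$ is logarithmic on $\widehat E_{x,b}$ whenever $j\in b$. Note that the $\eta_j$ are required to be globally defined.

We use the following result of Mochizuki \cite[Chapters 2, 7 and 16]{M3}. Take an irreducible algebraic integrable connection on a smooth quasi-projective variety. After pulling back to a cover $U$, there are a compactification $(X,D)$, an extension of the bundle to a vector bundle $E$ on $X$, and a holomorphic Higgs bundle $(G,\theta)$ on $U$, with the following property. At each $x\in D$ there is a finite set of germs $\fa\in\cO_x(*D)$, distinct modulo $\cO_x$, such that
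\begin{enumerate}
\item[(W1)] $(\widehat E_x,\nabla)=\bigoplus_\fa(\widehat E_\fa,\nabla)$, and $\nabla-d\fa$ is logarithmic on $\widehat E_\fa$;
\item[(W2)] near $x$, $(G,\theta)=\bigoplus_\fa(G_\fa,\theta_\fa)$ with $\rk G_\fa=\rk\widehat E_\fa$, and the eigenvalues of $2\theta_\fa-d\fa$ are bounded in a frame of $\Omega^1(\log D)$.
\end{enumerate}
Here (W1) is the resolution of turning points, also proved by Kedlaya \cite{Kedlaya}, followed by a Kawamata covering to remove ramification. The bundle $E$ is the Deligne--Malgrange lattice. The pair $(G,\theta)$ is the Higgs bundle of a good wild pluriharmonic metric, and (W2) compares its irregular values, with multiplicities, to those of $\nabla$.

\begin{proposition}\label{eigen}
After passing to a further cover, $(E,\nabla)$ has eigenforms.
\end{proposition}
\begin{proof}
The coefficients of $\det(T-2\theta)$ are sections of symmetric powers of $\Omega^1_U$. By (W2) they are meromorphic along $D$, so they are algebraic. The components of $\theta$ commute. Hence the polynomial factors as $\prod_j(T-\eta_j)$ over a finite extension of $\C(X)$.

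Let $f:X'\to X$ be a smooth projective model of this extension such that $D'=f^{-1}(D)$ has simple normal crossings. The $\eta_j$ are rational sections of $f^*\Omega^1_X$. They are locally bounded over $U$, so they define holomorphic $1$-forms on $X'-D'$.

Let $x'\in D'$ lie over $x$. By (W2), near $x'$ the $\eta_j$ fall into groups, of sizes $\rk\widehat E_\fa$, for which $\eta_j-f^*d\fa$ is a bounded section of $f^*\Omega^1(\log D)$. This section is then holomorphic, and it gives a logarithmic form on $X'$. Pull back (W1), and combine the summands for which the forms $f^*d\fa$ differ by logarithmic forms. This gives (\ref{blocks}).

Locally $\eta_j$ is the sum of a closed form and a logarithmic form. Thus $d\eta_j$ is a global section of $\Omega^2(\log D')$ which is exact on $X'-D'$. Global logarithmic forms inject into the cohomology of $X'-D'$ \cite{Deligne2}, so $d\eta_j=0$.
\end{proof}

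\subsection{Approximate projections}

Suppose now that $(E,\nabla)$ has eigenforms. For an irreducible component $D_i$, write $j\sim_ik$ if $\eta_j-\eta_k$ is logarithmic along $D_i$. Choose $\mu\ge1$ so that $\nabla$ and the $\eta_j$ have coefficients in $\Omega^1(\log D)(\mu D)$, and put $N=r\mu$. For $J\subset\{1,\dots,r\}$, put
\[
\cI_J=\cO\Bigl(-N\sum_i D_i\Bigr),
\]
where the sum is over those $i$ for which $J$ is not contained in a single class of $\sim_i$.

\begin{proposition}\label{proj}
There are smooth endomorphisms $e_1,\dots,e_r$ of $E$ on $X$ such that
\begin{enumerate}
\item $\sum_je_j=1$ and $\Tr e_j=1$;
\item $\nabla'=\nabla-\sum_j\eta_je_j$ is a smooth logarithmic connection;
\item if $w$ is a product of factors $e_j$ and $\nabla e_j$, and $J$ is the set of indices which occur in $w$, then $\Tr w$ is a section of $\cI_J\cA^*(\log D)$.
\end{enumerate}
\end{proposition}
\begin{proof}
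Define subsheaves of $E$ by $M_j^0=E$ and
\[
M_j^{k+1}=\ker\Bigl(\nabla-\eta_j:\;M_j^k\longrightarrow
\bigl(E(\mu D)/M_j^k\bigr)\otimes\Omega^1(\log D)\Bigr).
\]
The displayed map is $\cO$-linear by the Leibniz rule. Hence $M_j^k$ is coherent, and its formation commutes with completion. Its completion at $x\in D$ is a direct sum over the blocks of (\ref{blocks}). It contains $\widehat E_{x,[j]}$, where $[j]$ is the class of $j$.

Let $y$ be a smooth point of $D$, and let $z$ be a local equation of $D$. We claim that
\begin{equation}\label{contain}
\widehat M^k_{j,y}\subset\widehat E_{y,[j]}+z^k\widehat E_y.
\end{equation}
On a block $b\ne[j]$, the operator $\nabla-\eta_j$ is the sum of a logarithmic connection and a scalar form $\omega$ which is not logarithmic. Choose a logarithmic vector field $v$ for which $\omega(v)$ has a pole. Suppose that (\ref{contain}) holds for $k$, and let $s\in\widehat M_{j,y}^{k+1}$ lie in the block $b$. Then $s$ and $(\nabla_v-\eta_j(v))s$ are divisible by $z^k$. It follows that $\omega(v)s$ is divisible by $z^k$, and so $s$ is divisible by $z^{k+1}$. This proves the claim by induction.

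Put $k=N+\mu$ and $M_j=M_j^k$. Define $M_j'\subset E^\vee$ in the same way, using the dual connection and $-\eta_j$. Consider the conditions
\begin{equation}\label{linear}
e_jE\subset M_j,\qquad e_j^tE^\vee\subset M_j',\qquad
\sum_je_j=1,\qquad\Tr e_j=1
\end{equation}
on holomorphic endomorphisms $e_j$. They form an inhomogeneous $\cO$-linear system. At $x\in D$ there is a formal solution, in which $e_j$ is the projection onto $\widehat E_{x,[j]}$ divided by $|[j]|$. Completion is faithfully flat, so there is a holomorphic solution near $x$. On $U$ we can take $e_j=1/r$.

Choose a finite open covering of $X$ with local solutions $e_{\alpha,j}$. Let $\{\chi_\alpha\}$ be a subordinate partition of unity and put $e_j=\sum_\alpha\chi_\alpha e_{\alpha,j}$. Then (1) holds.

Return to a smooth point $y\in D_i$, and let $P_b$ be the projections of (\ref{blocks}). From (\ref{contain}), its dual version and (\ref{linear}),
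\begin{equation}\label{congr}
e_{\alpha,j}\equiv P_{[j]}e_{\alpha,j}P_{[j]},\qquad
\sum_{j\in b}e_{\alpha,j}\equiv P_b\pmod{z^k}.
\end{equation}
On each block, $\nabla$ is a logarithmic connection plus a scalar form. Within a block the $\eta_j$ differ by logarithmic forms. Thus (\ref{congr}) shows that $\nabla-\sum_j\eta_je_{\alpha,j}$ is logarithmic at $y$. By Hartogs' theorem it is logarithmic at the crossings as well. Averaging with the $\chi_\alpha$ gives (2).

Scalar forms act trivially on endomorphisms, and $k-\mu=N$. Hence (\ref{congr}) also shows that $\nabla e_{\alpha,j}$ is logarithmic at $y$, and that it is supported in the block $[j]$ modulo $z^N\Omega^1(\log D)$. Consider a product of factors $e_{\alpha,j}$ and $\nabla e_{\alpha,j}$, in which $\alpha$ may vary. It is logarithmic at $y$. If two different blocks occur, it lies in $z^N\Omega^*(\log D)\otimes\End E$. Again by Hartogs' theorem, its trace is a section of $\cI_J\Omega^*(\log D)$. The form $\Tr w$ in (3) is a sum of such traces, multiplied by products of the $\chi_\alpha$ and $d\chi_\alpha$.
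\end{proof}

\subsection{Descent equations}

Let $\xi_1,\dots,\xi_r$ be formal variables of degree one, with $d\xi_j=0$. For $J=\{j_0<\dots<j_m\}$, write $\xi_J=\xi_{j_0}\cdots\xi_{j_m}$ and say that it has \emph{weight} $|J|$. Put
\[
\mathcal B=\bigoplus_J\xi_J\,\Gamma\bigl(X;\cI_J\cA^*(\log D)\bigr),
\qquad \delta=\sum_j\frac{\partial}{\partial\xi_j}.
\]
The operators $d$ and $\delta$ anticommute. Both preserve $\mathcal B$, since $dz^N=Nz^N\,dz/z$ and $\cI_J\subset\cI_{J'}$ for $J'\subset J$. Substituting $\eta_j$ for $\xi_j$ gives a map $\ev$ from $\mathcal B$ to the smooth forms on $U$. It commutes with $d$ because the $\eta_j$ are closed.

\begin{lemma}\label{koszul}
\leavevmode
\begin{enumerate}
\item If $y\in\mathcal B$ has weights at least $m\ge2$ and $\delta y=0$, then $y=\delta h$ for some $h\in\mathcal B$ with weights at least $m+1$.
\item If $h\in\mathcal B$ has weights at least $p+1$, then $\ev(\delta h)\in F^pA^*(\log D)$.
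\end{enumerate}
\end{lemma}
\begin{proof}
The operator $\delta$ is linear over smooth functions. By a partition of unity, it is enough to prove (1) on stalks. Choose coordinates $z_1,\dots,z_n$ in which the branches of $D$ are coordinate hyperplanes. The $\cI_J$ then come from monomial ideals $I_J\subset\C[z]$. The stalk complex is obtained by tensoring $\bigoplus_J\xi_JI_J$ with a stalk of $\cA^*(\log D)$. This stalk is flat over $\C[z]$ \cite[Chapter VI]{Malgrange}.

The complex $\bigoplus_J\xi_JI_J$ is a direct sum over the monomials $z_1^{a_1}\cdots z_n^{a_n}$. The corresponding summand is spanned by those $\xi_J$ for which $J$ lies in a single class of $\sim_i$, for every branch with $a_i<N$. These $J$ are the faces of a disjoint union of simplices, and $\delta$ is the augmented simplicial boundary. The homology is thus concentrated in weight one, which proves (1).

For (2), we have
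\[
\ev(\delta\xi_J)=(\eta_{j_1}-\eta_{j_0})\wedge\dots\wedge(\eta_{j_m}-\eta_{j_0}),\qquad m\ge p.
\]
If $J$ lies in a single class of $\sim_i$, this $m$-form is logarithmic along $D_i$. Otherwise it becomes logarithmic along $D_i$ after multiplication by $z_i^N$, as $m\mu\le N$. Hence $\cI_J\cdot\ev(\delta\xi_J)\subset\Omega^m(\log D)$.
\end{proof}

\begin{proposition}\label{compare}
Suppose that $(E,\nabla)$ has eigenforms. Then for $p\ge2$, the class $\ch^{\cD}_p(E|_U)$ is the image of $\widehat\ch_p(\nabla)\in H^{2p-1}(U;\C/\Q(p))$.
\end{proposition}
\begin{proof}
Put $\Psi=\sum_j\xi_je_j$ and
\[
\Theta_t=(\nabla-t\Psi)^2=-t\,\nabla\Psi+t^2\Psi^2.
\]
As $\delta\Psi=\sum_je_j=1$, we have $\delta(\nabla\Psi)=0$ and $\delta(\Psi^2)=0$. Thus $\delta\Theta_t=0$. For $1\le m\le p$, put
\begin{equation}\label{Cm}
C_m=\int_0^1\frac{(1-t)^{p-m}}{(p-m)!\,(m-1)!}\,
\Tr\bigl(\Psi\,\Theta_t^{m-1}\bigr)\,dt.
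\end{equation}
By Proposition \ref{proj}(3), $C_m\in\mathcal B$. Its weights are at least $m$. From (\ref{CS}),
\[
\ev(C_p)=(-1)^{p+1}\CS_p(\nabla',\nabla).
\]

For $m\ge2$, applying $\delta$ to (\ref{Cm}) replaces the trace by $\Tr\Theta_t^{m-1}$. This vanishes at $t=0$, and
\[
\frac{d}{dt}\Tr\Theta_t^{m-1}=-(m-1)\,d\Tr\bigl(\Psi\,\Theta_t^{m-2}\bigr).
\]
Integrating by parts in $t$, we obtain the descent equations
\begin{equation}\label{descent}
\delta C_m=-dC_{m-1}\quad(2\le m\le p),\qquad dC_1=0.
\end{equation}
The last equation holds because $\Tr e_j=1$, so that $C_1$ is a constant multiple of $\sum_j\xi_j$.

Put $h_1=0$. We claim that for $2\le m\le p$ there are $h_m\in\mathcal B$, with weights at least $m+1$, such that
\begin{equation}\label{solve}
C_m-dh_{m-1}=\delta h_m.
\end{equation}
The left side has weights at least $m$. By Lemma \ref{koszul}(1), it suffices to check that $\delta$ kills it. For $m=2$ this is (\ref{descent}). For $m>2$, equation (\ref{descent}) and the previous case of (\ref{solve}) give
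\[
\delta C_m=-dC_{m-1}=-d\delta h_{m-1}=\delta dh_{m-1}.
\]
This proves the claim.

Taking $m=p$, we find $\ev(C_p)=d\ev(h_{p-1})+\ev(\delta h_p)$. By Lemma \ref{koszul}(2), $\CS_p(\nabla',\nabla)$ is the sum of an exact form on $U$ and an element of $F^pA^{2p-1}(\log D)$. Hence $\widehat\ch_p(\nabla')$ and $\widehat\ch_p(\nabla)$ have the same class in (\ref{DB}). By Proposition \ref{proj}(2), the former represents $\ch_p^{\cD}(E|_U)$.
\end{proof}

Now let $U$ and $E$ be as in Theorem \ref{thm1}. We may assume that $U$ is connected. By Chow's lemma and resolution of singularities, it has a quasi-projective cover, so we may assume that it is quasi-projective. As $E$ is flat, $c_1(E)$ is torsion in $H^2(U;\Z)$, and it is enough to show that $\ch_p^{\cD}(E)=0$ for $p\ge2$.

The Jordan--H\"older factors of an integrable connection are vector bundles, and $\ch_p^{\cD}$ is additive. We may therefore assume that the connection is irreducible. By Proposition \ref{eigen}, it acquires eigenforms on a cover. On that cover, Propositions \ref{compare} and \ref{reg} give $\ch_p^{\cD}(E)=0$. Since pullback is injective, the proof of Theorem \ref{thm1} is complete.

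On an affine variety every vector bundle has an algebraic connection. Theorem \ref{thm1} gives an obstruction to integrability which is invisible analytically.

\begin{proposition}\label{example}
Let $U$ be the complement of a smooth hyperplane section $D$ in a smooth cubic threefold $X$. There is an algebraic vector bundle on $U$ which is holomorphically trivial and has no algebraic integrable connection.
\end{proposition}
\begin{proof}
The kernel of $H^4_{\cD}(X;\Q(2))\to H^4_{\cD}(U;\Q(2))$ is a quotient of $\Pic(D)_\Q$. It is countable, since $D$ is a cubic surface. The lines on $X$ form a connected family on which the Abel--Jacobi map is not constant \cite{CG}. Hence there are lines $\ell$ and $\ell'$ such that $\ell-\ell'$ is nonzero in $H^4_{\cD}(U;\Q(2))$.

As $U$ is affine, the restriction of $[\cO_\ell]-[\cO_{\ell'}]$ to $K_0(U)$ has the form $[E]-[\cO^r]$. It vanishes in topological $K$-theory. After increasing $r$, the bundle $E$ is topologically trivial, and so it is holomorphically trivial \cite{Grauert}. However, $\ch_2^{\cD}(E)=\ell-\ell'\ne0$.
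\end{proof}

\section{Logarithmic Connections}\label{log}

In this section $E$ is a vector bundle on $X$ with an integrable connection $\nabla:E\to E\otimes\Omega^1(\log D)$. We allow the smooth divisors $D_i$ to be disconnected. For a set $I$ of indices, let $\nu_I:D_I\to X$ be the inclusion of $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=X$.

The residues $\Gamma_i\in\End(E|_{D_i})$ commute on intersections and have locally constant eigenvalues. Thus
\[
E|_{D_I}=\bigoplus_{\lambda\in\C^I}E_{I,\lambda},
\]
where the $E_{I,\lambda}$ are the joint generalized eigenbundles. We fix a $\Q$-linear map $\tau:\C\to\Q$ with $\tau(1)=1$. We may assume that $n\ge2$, since otherwise the groups in question vanish.

\subsection{The case of nilpotent residues}

A local system with unipotent monodromy around $D$ does not extend to $X$. Near each point of $D$, however, it has a filtration whose quotients extend. These filtrations cannot in general be chosen compatibly. We avoid choosing them by passing to $K$-theory.

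Let $A$ be a field or a smooth $\C$-algebra. For $W\subset X$ open, consider the exact category of local systems of finitely generated projective $A$-modules on $W-D$ with unipotent monodromy around $D$. Let $\mathcal K_A(W)$ be its $K$-theory space. The constant local systems define a map from the constant presheaf $K(A)$ to $\mathcal K_A$.

\begin{lemma}\label{stalk}
This map is a weak equivalence on every stalk.
\end{lemma}
\begin{proof}
Suppose that $l$ branches of $D$ pass through $x$. Since $K$-theory commutes with filtered colimits, the stalk at $x$ is the $K$-theory of the category $\mathcal P$ of finitely generated projective $A$-modules with $l$ commuting unipotent automorphisms. Let $\mathcal M$ be the abelian category obtained by allowing all finitely generated $A$-modules.

An object of $\mathcal M$ is a module over $A[t_1,\dots,t_l]/(t_1,\dots,t_l)^k$ for some $k$, where $1+t_i$ is the $i$-th automorphism. This ring is finite and free over $A$, and $A$ has finite global dimension. Hence the object has a finite resolution by objects of $\mathcal P$. Quillen's resolution theorem gives $K(\mathcal P)\simeq K(\mathcal M)$.

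The powers of $(t_1,\dots,t_l)$ filter each object of $\mathcal M$, and the automorphisms act trivially on the quotients. By d\'evissage and the regularity of $A$, the map $K(A)\to K(\mathcal M)$ is an equivalence \cite[Sections 4 and 5]{Quillen}.
\end{proof}

We work in the homotopy category of simplicial presheaves on $X$, in which stalkwise weak equivalences are inverted \cite{Jardine}. In this category, morphisms from the point to an Eilenberg--MacLane object compute sheaf cohomology.

Let $V$ be a local system on $U$ with unipotent monodromy around $D$. It defines a morphism from the point to $\mathcal K_A\simeq K(A)$. Composing with $u_m$, we obtain
\[
\kappa_m(V)\in H^m(X;K_m(A)_\Q).
\]
Property (K1) holds because the morphism depends only on the class of $V$ in $\pi_0\mathcal K_A(X)$. Properties (K2) and (K3) hold because base change and the conjugate dual are exact, commute with restriction and preserve constant local systems.

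\begin{proposition}\label{nilp}
If the $\Gamma_i$ are nilpotent, then $\ch_p^{\cD}(E)=0$ in $H^{2p}_{\cD}(X;\Q(p))$ for $p\ge2$.
\end{proposition}
\begin{proof}
The bundle $E$ is Deligne's canonical extension of its local system $V$. Canonical extension is exact, commutes with restriction and takes constant local systems to trivial bundles \cite[II.5]{Deligne1}. It therefore defines a map $\mathcal K_\C\to\mathcal K^{an}$, where $\mathcal K^{an}$ is the $K$-theory presheaf of holomorphic vector bundles.

The universal Chern character is a morphism from $\mathcal K^{an}$ to the Eilenberg--MacLane object of the Deligne complex $\Q(p)_{\cD}[2p]$ \cite{Beilinson,Gillet}. It is natural in the complex manifold. Its restriction to the constant presheaf $K(\C)$ is thus pulled back from a point. This restriction is the additive class defined by Beilinson's regulator
\[
\rho^B:K_{2p-1}(\C)\to\C/\Q(p),
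\]
followed by $\C/\Q(p)[-1]\to\Q(p)_{\cD}$. By Lemma \ref{stalk}, $\ch_p^{\cD}(E)$ is the image of $\rho^B\kappa_{2p-1}(V)$.

The regulator $\rho^B$ is rigid. Indeed, for a connected complex manifold $S$ and $p\ge2$ we have $H^1(S;\Q(p)_{\cD})=\C/\Q(p)$.

We now repeat the proof of Proposition \ref{reg} for the classes on $X$. Replace $\mathcal R$ by the closed subscheme on which the loops around the components of $D$ act unipotently. This subscheme is defined over $\Q$, and subquotients of such local systems again have unipotent monodromy. It remains to check that the path (\ref{circle}) stays in the subscheme.

Restrict to a disc transverse to $D$ at a general point. For a tame harmonic bundle on the punctured disc, the monodromy eigenvalues are $\exp(-2\pi i\alpha+4\pi\operatorname{Im}\zeta)$, up to sign conventions. Here $(\alpha,\zeta)$ runs over the pairs consisting of a parabolic weight and a residue eigenvalue of the Higgs bundle \cite{S1}. In our case each $\zeta$ is purely imaginary, so unipotency forces $\zeta=0$ and $\alpha\in\Z$. Replacing $\theta$ by $e^{i\phi}\theta$ replaces $(\alpha,\zeta)$ by $(\alpha,e^{i\phi}\zeta)$. Hence $\nabla_\phi$ has unipotent monodromy, and $\rho^B\kappa_{2p-1}(V)=0$.
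\end{proof}

\subsection{Residues in the kernel of $\tau$}

\begin{lemma}\label{betti}
Suppose that all eigenvalues of the $\Gamma_i$ lie in $\ker\tau$. Then $\ch_p(E)=0$ in $H^{2p}(X;\Q)$ for $p\ge1$. Every saturated $\nabla$-invariant subsheaf of $E$ has $c_1=0$ in $H^2(X;\Q)$.
\end{lemma}
\begin{proof}
The Atiyah class $\operatorname{At}(E)$ is, up to sign, the image of $(\Gamma_i)$ under the connecting map of the residue sequence \cite[Appendix B]{EV1}. By the projection formula, $\Tr\operatorname{At}(E)^p$ is, up to sign, the sum of the Gysin images of the classes $\Tr\bigl(\Gamma_i\operatorname{At}(E|_{D_i})^{p-1}\bigr)$.

The nilpotent part of $\Gamma_i$ does not contribute to this trace. To see this, pass to a smooth modification of $D_i$ on which the generic kernels of its powers extend to subbundles. The Atiyah class has a cocycle representative preserving this flag, so the trace vanishes there. Pullback to the modification is injective on Hodge cohomology.

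It follows that in $H^{2p}(X;\Q)\otimes\C$,
\[
p\,\ch_p(E)=-\sum_{i,\lambda}\lambda\,(\nu_i)_*\ch_{p-1}(E_{i,\lambda}).
\]
Applying $1\otimes\tau$ gives the first statement. The determinant of a saturated invariant subsheaf is a line bundle with a logarithmic connection, whose residues are sums of eigenvalues of the $\Gamma_i$. The first statement applied to this line bundle gives the second.
\end{proof}

Fix an ample divisor $H$. Stability will mean slope stability with respect to $H$. We use three results on logarithmic connections and logarithmic Higgs sheaves.
\begin{enumerate}
\item[(H1)] A semistable integrable logarithmic connection has a Griffiths transverse filtration whose associated graded Higgs sheaf is torsion-free and semistable \cite[Section 5]{L1}. The construction is due to Simpson in the case of curves \cite{S3}.
\item[(H2)] If $(G,\theta)$ is a stable reflexive logarithmic Higgs sheaf with $c_1(G)H^{n-1}=0$, then $\ch_2(G)H^{n-2}\le0$. If equality holds, then $G$ is locally free \cite{M1}, \cite[Section 2]{L2}.
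\item[(H3)] Suppose that equality holds in (H2), and that $(G,\theta)\cong(G,t\theta)$ for all $t\in\C^*$. Then $(G,\theta)$ comes from a polarized complex variation of Hodge structure with unipotent monodromy around $D$. The Hodge filtration extends to a filtration of the canonical extension, with associated graded bundle $G$ \cite[Chapters 9 and 10]{M1}, \cite{M2}.
\end{enumerate}

\begin{proposition}\label{kernel}
Suppose that all eigenvalues of the $\Gamma_i$ lie in $\ker\tau$. Then $E$ has the same class in $K_0(X)$ as a bundle which has an integrable logarithmic connection with nilpotent residues. In particular, $\ch_p^{\cD}(E)=0$ for $p\ge2$.
\end{proposition}
\begin{proof}
By Lemma \ref{betti}, $(E,\nabla)$ is semistable of degree zero. Let $(G,\theta)$ be the graded Higgs sheaf from (H1), so that $[G]=[E]$ in $K_0(X)$. Let $G_1,\dots,G_q$ be the torsion-free stable factors of a Jordan--H\"older filtration of $(G,\theta)$. They have degree zero.

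Put $T_j=G_j^{\vee\vee}/G_j$, which is supported in codimension at least two. By (H2),
\[
\ch_2(G_j)H^{n-2}\le\ch_2(G_j^{\vee\vee})H^{n-2}\le0.
\]
By Lemma \ref{betti}, the left sides add up to zero. Hence equality holds throughout.

The grading gives $(G,\theta)\cong(G,t\theta)$ for $t\in\C^*$. The reflexive hulls of the Jordan--H\"older factors are unique up to order, so $\C^*$ permutes their isomorphism classes. As $\C^*$ has no proper subgroup of finite index, it fixes each of them. By (H3), $[G_j^{\vee\vee}]=[E_j]$, where $E_j$ has a connection with nilpotent residues. Thus
\[
\sum_j[T_j]=\sum_j[E_j]-[E].
\]
By Lemma \ref{betti}, the right side has zero Chern character in $H^*(X;\Q)$. If some $T_j$ were nonzero, the lowest term of $\sum_j\ch(T_j)$ would be the class of a nonzero effective cycle, which is impossible. Hence $[E]=[\bigoplus_jE_j]$. The last statement follows from Proposition \ref{nilp}.
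\end{proof}

\subsection{The general case}

We now allow arbitrary residues. In $CH^*(X)_\Q$, put
\begin{equation}\label{Phi}
\Phi(E)=\sum_I\ \sum_{\lambda\in\C^I}(\nu_I)_*
\left(\ch(E_{I,\lambda})\prod_{i\in I}\frac{e^{\tau(\lambda_i)D_i}-1}{D_i}\right).
\end{equation}
The fractions are understood as power series in $D_i$. The term with $I=\emptyset$ is $\ch(E)$, and the other terms are supported on $D$. For a line bundle with residues $\lambda_i$, we have $\Phi(E)=\ch(E)\,e^{\sum\tau(\lambda_i)D_i}$. In general one can regard $\Phi(E)$ as a parabolic Chern character, in the sense of \cite{IS1}, with weights given by the numbers $\tau(\lambda_i)$.

\begin{theorem}\label{thm2}
Let $E$ have an integrable logarithmic connection on $(X,D)$, and let $\tau:\C\to\Q$ be any $\Q$-linear map with $\tau(1)=1$. Then for all $p\ge2$, the codimension-$p$ component of $\Phi(E)$ has zero image in $H^{2p}_{\cD}(X;\Q(p))$.
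\end{theorem}
\begin{proof}
Choose $m\ge1$ so that $m\tau(\lambda)\in\Z$ for all eigenvalues $\lambda$ of the residues. By Kawamata's covering lemma \cite{Kawamata}, there is a finite flat cover $f:X'\to X$ with $f^*D_i=mD_i'$, where the $D_i'$ are smooth and have simple normal crossings. The residues of $f^*E$ are $mf^*\Gamma_i$. We have $f^*(\nu_I)_*=m^{|I|}(\nu_I')_*f^*$ and
\[
f^*\,\frac{e^{wD_i}-1}{D_i}=\frac1m\,\frac{e^{mwD_i'}-1}{D_i'}.
\]
Hence $f^*\Phi(E)=\Phi(f^*E)$. We may therefore assume that $\tau(\lambda)\in\Z$ for all eigenvalues $\lambda$.

Fix an index $i$ and an eigenvalue $\lambda$ of $\Gamma_i$. Let $E'$ be the kernel of $E\to E_{i,\lambda}$. It is locally free, and $\nabla$ is logarithmic on it. There is an exact sequence
\begin{equation}\label{hecke}
0\to E_{i,\lambda}(-D_i)\to E'|_{D_i}\to\bigoplus_{\lambda'\ne\lambda}E_{i,\lambda'}\to0.
\end{equation}
The residue has eigenvalue $\lambda+1$ on the subbundle and is unchanged on the quotient.

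We claim that $\Phi(E')=\Phi(E)$. Take $I$ not containing $i$, and take $\sigma\in\C^I$. Put $Q=E_{I\cup\{i\},(\sigma,\lambda)}$ and $w=\tau(\lambda)$. By transversality there is an exact sequence
\[
0\to E'_{I,\sigma}\to E_{I,\sigma}\to Q\to0.
\]
We omit the pushforward and the factors indexed by $I$, which are common to the terms that follow. By Riemann--Roch for $D_{I\cup\{i\}}\subset D_I$, the term of (\ref{Phi}) indexed by $(I,\sigma)$ changes by
\[
-\ch(Q)\,\frac{1-e^{-D_i}}{D_i}.
\]
By (\ref{hecke}), the terms indexed by $I\cup\{i\}$ and extending $\sigma$ change by
\[
\ch(Q)\,\frac{e^{-D_i}\bigl(e^{(w+1)D_i}-1\bigr)-\bigl(e^{wD_i}-1\bigr)}{D_i}
=\ch(Q)\,\frac{1-e^{-D_i}}{D_i}.
\]
The two changes cancel, which proves the claim.

Let $k$ be an integer which is at least as large as all of the $\tau(\lambda)$. After finitely many such modifications we reach a bundle $E''$ for which $\tau(\lambda)=k$ for every eigenvalue. Then
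\[
\Phi(E)=\Phi(E'')=\ch(E'')\prod_ie^{kD_i}=\ch\bigl(E''(kD)\bigr).
\]
The residue eigenvalues of $E''(kD)$ are the numbers $\lambda-k$, which lie in $\ker\tau$. The theorem now follows from Proposition \ref{kernel}.
\end{proof}

For example, when $p=2$ the theorem says that in $H^4_{\cD}(X;\Q(2))$,
\begin{align*}
\ch_2(E)={}&-\sum_{i,\lambda}(\nu_i)_*\Bigl(\tau(\lambda)\,c_1(E_{i,\lambda})
+\tfrac12\tau(\lambda)^2\rk(E_{i,\lambda})\,D_i\Bigr)\\
&-\sum_{i<j}\ \sum_{\lambda,\lambda'}\tau(\lambda)\tau(\lambda')\,
(\nu_{ij})_*\rk\bigl(E_{ij,(\lambda,\lambda')}\bigr).
\end{align*}

Finally, suppose that the $\Q$-span of the residue eigenvalues does not contain $1$. Then $\tau$ can be chosen to vanish on all of them. In this case the Deligne Chern classes $c_p(E)$, $p\ge2$, are torsion on $X$ itself.

\end{document}
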